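\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sj}{\mathsf j}

\title[Ground States of Mean Field Lattice Fermions]{Ground States of Mean Field Lattice Fermions: Exactness of the Ghost Gutzwiller Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of lattice fermions with arbitrary on-site interactions in the limit of large coordination number. It is given by the ghost Gutzwiller variational principle, and $L$ auxiliary modes per site leave an error of order $e^{-c\sqrt L}$, uniformly in the interaction. In particular, the ground state energy of the Hubbard model on $\mathbb Z^d$ converges as $d\to\infty$ at every coupling and chemical potential.
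\end{abstract}

\section{Introduction}

The thermodynamics of mean field quantum spin glasses is best understood when the random part of the Hamiltonian is classical. Crawford \cite{Cr} proved that the free energy of the Sherrington--Kirkpatrick model in a transverse field has a limit, which was later identified in \cite{AB,MW}. He also proved a universality theorem for Hamiltonians that are linear in many small independent couplings. His existence proof needs a positive path measure, and it leaves aside models whose random terms do not commute. One fermionic model of that kind, the SYK model, was recently solved by He \cite{He}.

Here we treat fermions which hop in a mean field fashion and interact strongly on each site. The basic example is the Hubbard model
\begin{equation}\label{hub}
H=\sum_{x<y}g_{xy}\sum_{\sigma}\big(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma}\big)
+\sum_x\big(Un_{x\uparrow}n_{x\downarrow}-\mu(n_{x\uparrow}+n_{x\downarrow})\big).
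\end{equation}
In its disordered version, $g_{xy}=J_{xy}/\sqrt N$ on the complete graph, with independent $J_{xy}$. In the version of Metzner and Vollhardt \cite{MV}, $g_{xy}=-1/\sqrt{2d}$ on the edges of $\mathbb Z^d$, and $d\to\infty$. Both limits retain the competition between hopping and interaction, and they are the basis of dynamical mean field theory \cite{GKKR}. A non-perturbative theory of the limit $d=\infty$ appears in Rivasseau's list of open problems \cite{Ri}. There are two obstacles to finding the energy. At general filling no positive path measure is available. Moreover, the mean field equations can have several solutions, and one has to know which of them the lattice selects.

A candidate answer comes from variational methods. Gutzwiller's approximation \cite{Gu} evaluates the energy of a locally deformed Fermi sea, and diagrammatic arguments indicate that the evaluation is exact at $d=\infty$ \cite{MV,BWG}. Lanat\`a, Lee, Yao and Dobrosavljevi\'c \cite{LLYD} enlarged the Fermi sea by auxiliary ``ghost'' modes. Giuli et al.\ \cite{GL} showed that with infinitely many ghosts this scheme becomes dynamical mean field theory. Those works take the limit of infinite coordination for granted.

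We prove that the ghost Gutzwiller minimum is the true ground state energy in this limit. The result holds for all on-site interactions and for a large class of hopping matrices, random or not, with no assumption of symmetry, of a gap, or of uniqueness. The published rigorous results that we know of concern other regimes. Product state approximations on graphs of high degree \cite{BH,KZE,Ne} do not reach the present scaling, since even product states carry no hopping energy. The Bose--Hubbard model, whose mean field theory is static, is treated in \cite{FPP}. An approximate form of the dynamical mean field equations is studied in \cite{CKP}, without reference to the lattice limit.

A theme of the proofs is to work only with states in which spatial averages do not fluctuate. In such a state the rest of the lattice acts on a given site as a bath of free fermions. For the upper bound we never evaluate the Gutzwiller wave function. We instead turn ghost sites into interacting sites by a local dissipative dynamics, while a penalty holds the remaining ghosts in place. For the lower bound we read the ghosts off an almost exact ground state.

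Section \ref{results} states the theorems. Section \ref{fields} develops the locality estimates. Sections \ref{upper} and \ref{lower} prove the two bounds. Section \ref{limits} establishes the limits for the two versions of \eqref{hub}.

\section{Results}\label{results}

For each $n$, let $\Lambda=\Lambda_n$ be a set of $N$ sites. Each site carries a fixed even number $m$ of Majorana operators, which are self-adjoint and satisfy $\{\gamma_{xa},\gamma_{yb}\}=2\delta_{xy}\delta_{ab}$. We consider
\begin{equation}\label{ham}
H=\frac i4\sum_{x,y}\gamma_x\cdot T_{xy}\gamma_y+\sum_x h_x .
\end{equation}
Here $T$ is real and antisymmetric, with $m\times m$ blocks $T_{xy}$ and $T_{xx}=0$. The $h_x$ are even self-adjoint polynomials in $\gamma_x$, bounded uniformly in $x$ and $n$. We write $E_0$ for the lowest eigenvalue of $H$. The model \eqref{hub} has $m=4$ and $T=g\otimes\sj$, with $\sj$ antisymmetric of norm one.

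Put $W_{xy}=\|T_{xy}\|$. Large coordination is expressed by the assumption that for every $c>0$,
\begin{equation}\label{HD}
\sup_n\max_x\,(e^{cW})_{xx}<\infty,\qquad \lim_{n\to\infty}\max_{x\ne y}\,(e^{cW})_{xy}=0 .
\end{equation}
Let $\tau=\sup_n\max_x\sum_yW_{xy}^2$. Condition \eqref{HD} holds on the tori $(\mathbb Z/\ell)^d$, $\ell\ge3$, with $W_{xy}=(2d)^{-1/2}$ on edges and $d\to\infty$. Indeed, $e^{cW}$ is then a tensor product of $d$ matrices with diagonal entries $1+O(d^{-1})$ and other entries $O(d^{-1/2})$.

A \emph{covariance} is a real antisymmetric matrix of norm at most one. A state on Majorana operators $\eta_\alpha$ has covariance $\Gamma$ if $\omega(\eta_\alpha\eta_\beta)=\delta_{\alpha\beta}+i\Gamma_{\alpha\beta}$. An \emph{impurity state} is an even state $\Phi$ on $\gamma_1,\dots,\gamma_m$ and $L$ further Majorana operators $f_1,\dots,f_L$, the bath, such that the real matrices defined by
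\[
\Phi(f_\alpha f_\beta)=\delta_{\alpha\beta}-iD_{\alpha\beta},\qquad \Phi(\gamma_af_\alpha)=iM_{a\alpha}
\]
satisfy $\|D\|<1$. Set $S=(1+D^2)^{1/2}$ and $R=MS^{-1}$. Since the covariance of $\Phi$ is a contraction, $M^{\mathsf T}M\le S^2$, and so $\|R\|\le1$.

Given an impurity state $\Phi_x$ at each site, let $R=\bigoplus_xR_x$ and $T_R=R^{\mathsf T}TR$. The ghost Gutzwiller energy, in the embedding form of \cite{LY,LLYD}, is
\begin{equation}\label{gga}
\cE_L=\inf_{\Phi,\Gamma}\cE(\Phi,\Gamma),\qquad
\cE(\Phi,\Gamma)=\sum_x\Phi_x(h_x)+\frac14\tr(T_R\Gamma).
\end{equation}
Here $\Gamma$ ranges over the covariances on $\mathbb R^{\Lambda}\otimes\mathbb R^L$ with $\Gamma_{xx}=D_x$ for all $x$. Adding a bath mode in the tracial state shows that $\cE_L$ is nonincreasing in $L$.

\begin{theorem}\label{main}
Assume \eqref{HD}. For every $L$,
\[
\liminf_{n\to\infty}\frac{\cE_L-E_0}{N}\ge0 .
\]
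If $q\ge1$ is an integer and $L\ge3mq^2$, then
\[
\limsup_{n\to\infty}\frac{\cE_L-E_0}{N}\le 3m\sqrt\tau\;2^{-q/2}.
\]
\end{theorem}

\begin{remark}
The case $L=m$ contains the usual Gutzwiller approximation, which is therefore asymptotically an upper bound. The second estimate does not involve the $h_x$. Thus $O(\log^2(1/\varepsilon))$ bath modes give accuracy $\varepsilon$ at every interaction strength. The impurity states in \eqref{gga} may depend on the site, as they must if magnetic or charge order is to be included.
\end{remark}

Next we turn to the two examples. In both, $h_x=h$ is arbitrary and $T=g\otimes\sj$, where $\sj$ is real antisymmetric with $\|\sj\|\le1$.

\begin{corollary}\label{cubic}
Let $e(d)$ be the ground state energy per site on $\mathbb Z^d$, with $g_{xy}=-1/\sqrt{2d}$ for nearest neighbors. Then $\lim_{d\to\infty}e(d)$ exists.
\end{corollary}

For the disordered model a single impurity suffices. Let $\rho$ be the semicircle law on $[-2,2]$ and define
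\[
e_L=\inf\Big\{\Phi(h)+\frac14\int t\,\tr\big(R^{\mathsf T}\sj R\,\Gamma(t)\big)\,\rho(dt)\Big\}.
\]
The infimum is over impurity states $\Phi$ with $L$ bath modes and measurable families of $L\times L$ covariances $\Gamma(t)$ with $\int\Gamma\,d\rho=D$.

\begin{theorem}\label{random}
Let $g_{xy}=g_{yx}=J_{xy}/\sqrt N$, where the $J_{xy}$, $x<y$, are i.i.d.\ with mean $0$, variance $1$ and finite third moment. Then $E_0/N$ converges in probability to $e=\lim_Le_L$. Moreover $e\le e_L\le e+3m2^{-q/2}$ for $L\ge3mq^2$.
\end{theorem}

\begin{remark}
We obtain no rate in $d$, and we do not treat positive temperature or random spin exchange. The relation \cite{GL} between \eqref{gga} and the equations of dynamical mean field theory is not used below.
\end{remark}

\section{Local Fields and Sharp States}\label{fields}

Fix a free ultrafilter on $\mathbb N$. From now on $\lim$, $o(1)$ and ``for large $n$'' refer to it. As it is arbitrary, it suffices to prove the limit statements in this sense. We allow a bounded number of auxiliary Majorana operators at each site. Write $G^c=e^{cW}$, so that $G^cG^{c'}=G^{c+c'}$. By \eqref{HD}, the entries of $G^c$ are bounded and the off-diagonal ones tend to zero uniformly.

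A \emph{diagram} is a finite connected multigraph without loops, with a root $o$ and a parity at each vertex. We require that every bridge separate from $o$ a set of vertices of odd total parity. A \emph{monomial} is a family of operators
\[
A_x=\sum_{\varphi}\ \prod_{e=(u,v)}w^e_{\varphi(u)\varphi(v)}\ \prod_vB^v_{\varphi(v)},\qquad x\in\Lambda .
\]
The sum is over injections $\varphi$ of the vertices into $\Lambda$ with $\varphi(o)=x$. The scalars satisfy $|w^e_{yz}|\le cG^c_{yz}$. The operator $B^v_y$ belongs to the site $y$, has the parity of $v$, and has norm at most $c$. The diagram and $c$ do not depend on $n$.

A \emph{field} is a finite sum of monomials. A set of fields is \emph{bounded} if the number of monomials, the size of their diagrams and $c$ are bounded on it. The estimates below are automatically uniform on bounded sets, since one may pick the worst field for each $n$. We single out three kinds of monomials, and use the same names for their sums. A monomial is
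\begin{itemize}
\item \emph{negligible} if two distinct vertices are joined by three edge-disjoint paths;
\item a \emph{cavity field} if the root carries a scalar and meets exactly one edge;
\item \emph{macroscopic} if the root carries a scalar and meets no bridge.
\end{itemize}
The basic cavity field is $\psi_x=\sum_yT_{xy}\gamma_y$. With $\delta=i[H,\cdot\,]$ we have $\delta\gamma_x=\psi_x+\nu_x$, where $\nu_x=i[h_x,\gamma_x]$ is on-site.

Fields are preserved by the following operations:
\begin{enumerate}
\item[(a)] adjoints and products $A_xA'_x$;
\item[(b)] $A\mapsto\sum_{y\ne x}w_{xy}A_y$, for odd $A$ and $|w|\le cG^c$;
\item[(c)] $A\mapsto[\sum_yX_y,A_x]$ for an even field $X$, and in particular $\delta$;
\item[(d)] \emph{hopping layers}, that is, the automorphisms $\gamma\mapsto e^{tT}\gamma$;
\item[(e)] \emph{local channels}, which act at each site by adjoining ancillas in an even state, applying a unital map $Z\mapsto\sum K^*ZK$ with even $K$, and discarding modes.
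\end{enumerate}
Indeed, (e) acts separately on each vertex operator. In the other cases we first form a joined diagram. In (a) we join the roots, in (b) we attach a new root by an edge, and in (c) we join at a common vertex. In (d) we attach a leaf for each Majorana operator that moves to another site. The parity condition holds for the joined diagram; in (c) this is because both sides of a bridge of an even diagram are odd.

Sorting the terms according to which vertices fall on the same site now gives monomials whose diagrams are quotients of the joined one. A quotient has no new bridges, and a surviving bridge keeps its two sides. Distinct vertices of one monomial are never identified. Hence the operations also preserve negligible fields, and they map bounded sets to bounded sets.

The first lemma is a fermionic version of the graph estimates of \cite{MS,Ma}.

\begin{lemma}\label{count}
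Every field satisfies $\sup_{n,x}\|A_x\|<\infty$. If $A$ is negligible, then $\max_x\|A_x\|\to0$.
\end{lemma}

\begin{proof}
The depth of a diagram is the largest number of bridges separating a vertex from the root. We use induction on the depth.

A diagram of depth zero is built from the root by adding ears, which are paths with old endpoints and new interior vertices. Bound all terms in absolute value and sum over the ears in reverse order. An ear with $k$ edges and endpoints at $y,z$ contributes at most $c^kG^{kc}_{yz}$. If all ears are closed, any two vertices can be separated by removing two edges. So a negligible diagram has an ear with distinct endpoints, which contributes $o(1)$.

Next let $A$ be a cavity monomial of depth $k\ge1$. It is odd, and $\|A_x\|^2\le\|\{A_x^*,A_x\}\|$. In the anticommutator, terms with disjoint supports cancel. In all other terms both edges at the root lie on a cycle, so the depth is less than $k$. Both claims follow for $A$.

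For a general monomial of depth $k$ we use a second induction, on the number of vertices. Its diagram consists of the bridgeless component of the root and of branches attached to that component by bridges. Each branch defines a cavity monomial of depth at most $k$. Drop the requirement that different pieces occupy different sites. The resulting sum is bounded by the depth zero estimate times the norms of the branches. It differs from $\pm A_x$ by monomials with fewer vertices and depth at most $k$. If $A$ is negligible, then so is one of the pieces, and so are all these correction terms.
\end{proof}

Let $\delta^\circ$ be defined like $\delta$, but without the terms of $H$ that involve the root site.

\begin{lemma}\label{alg}
Let $Y$ be macroscopic and let $\phi,\phi'$ be cavity fields.
\begin{enumerate}
\item The graded commutator of $Y$ with any field is negligible. In particular, $\max_x\|Y_x\|\to0$ if $Y$ is odd.
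\item $\{\phi,\phi'\}$ is macroscopic, and $\phi$ anticommutes with odd operators at the root.
\item $\delta Y$ is macroscopic up to a negligible field, $\delta^\circ\phi$ is a cavity field, and
\begin{equation}\label{eom}
\delta\phi=\delta^\circ\phi-\tfrac12\textstyle\sum_a\gamma_a\{\psi_a,\phi\}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first observe that
\begin{itemize}
\item[$(*)$] a macroscopic diagram becomes negligible when a path of new edges joins the root to another of its vertices.
\end{itemize}
To see this, continue the new path along a shortest old path toward $o$. The last edge of the old path lies on a cycle through $o$. Stop at the first vertex $v$ of that cycle. Then $v\neq o$, and our path and the two arcs of the cycle are three edge-disjoint paths from $o$ to $v$.

In a graded commutator, only terms with a common non-root vertex survive. This gives (1) by $(*)$, and it also gives (2). The terms of $H$ involving $x$ add up to the field $h_x+\frac i2\gamma_x\cdot\psi_x$. With (1) and (2), this gives (3).
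\end{proof}

A sequence $\omega=(\omega_n)$ of even states is \emph{sharp} if $\max_x\Var_{\omega_n}(Y_x)\to0$ for every even macroscopic field $Y$.

\begin{lemma}\label{sharp}
Every sequence of quasi-free states is sharp. Hopping layers and local channels preserve sharpness.
\end{lemma}

\begin{proof}
Purify a quasi-free state to a Fock vacuum $\Omega$ with annihilation operators $a_j$. The number operator is at least one on $\Omega^\perp$, so
\[
\Var(Y_x)\le\sum_j\|[a_j,Y_x]\Omega\|^2\le\frac12\sum_{y,b}\big\|[\gamma_{yb},Y_x]\Omega\big\|^2 .
\]
The right side is the expectation of a field whose diagrams consist of two copies of diagrams of $Y$ with a common non-root vertex. It is negligible by $(*)$.

If $\mathcal N$ is a local channel, then $\mathcal N(Y)$ is macroscopic. Also $\mathcal N(Y^*Y)-\mathcal N(Y)^*\mathcal N(Y)$ is negligible, for the same reason as above. Finally, apply a hopping layer to $Y$. The terms in which a new leaf falls on the root are negligible by $(*)$, and the others are macroscopic.
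\end{proof}

The next estimate is a Lieb--Robinson bound \cite{LR} at complex times.

\begin{lemma}\label{analytic}
For on-site fields $O,O'$ we have $\|\delta^kO_x\|\le C^{k+1}k!$. If $O,O'$ are odd, then $\|\{\delta^jO_x,\delta^kO'_y\}\|\le C_{jk}G^C_{xy}$.
\end{lemma}

\begin{proof}
Write $A(z)=e^{izH}Ae^{-izH}$, and let $b(r)$ be the maximum of $\|\gamma_{xa}(z)\|$ over $x,a$ and $|z|\le r$. Suppose that $r\le1$ and $b(r)\le2$. For an odd operator $X$, put $f_x(z)=\max_a\|\{\gamma_{xa}(z),X\}\|$. The equation $\delta\gamma=\psi+\nu$, the Leibniz rule and Gronwall's lemma give $f(z)\le CG^Cf(0)$ entrywise. Using this twice,
\[
\|\{\gamma_{xa}(z),\gamma_{yb}(z')\}\|\le CG^C_{xy},\qquad |z|,|z'|\le r .
\]
Hence $\|\psi_{xa}(z)\|^2\le\|\{\psi_{xa}(z),\psi_{xa}(\bar z)\}\|\le C(WG^CW)_{xx}\le C$, and so $b(r)\le1+Cr$. By continuity, $b(r_0)\le2$ for some $r_0>0$ independent of $n$. Cauchy's formula completes the proof.
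\end{proof}

Given states $\omega_n$ and sites $x_n$, the functional $\omega(A)=\lim\omega_n(A_{x_n})$ is a state on the algebra of fields. We call it a \emph{local limit} and denote its GNS vector by $\Psi$. In the GNS representation, fields are bounded and negligible fields vanish. Even macroscopic fields are central, so those of variance zero act as scalars.

\begin{lemma}\label{hilbert}
Let $\mathcal X$ be a $\delta$-invariant complex space of fields such that, in a local limit,
\begin{equation}\label{gs}
\omega(\delta(A^*B))=0,\qquad \operatorname{Re}\omega(A^*[H,A])\ge0\qquad(A,B\in\mathcal X).
\end{equation}
Then $\delta(A\Psi)=(\delta A)\Psi$ is well defined on $\mathcal X\Psi$. Suppose $w$ lies in the range of this operator and is a linear combination of vectors $\delta^jO\Psi$ with on-site $O\in\mathcal X$. Then $iw$ lies in the closed \emph{real} span of the vectors $\delta^kw$.
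\end{lemma}

\begin{proof}
By \eqref{gs}, $\mathcal L=-i\delta$ is well defined, symmetric and nonnegative. Take its Friedrichs extension. The spectral measure of $w$ is carried by $(0,\infty)$, and it has an exponential moment by Lemma \ref{analytic}. Polynomials are therefore dense in $L^2$ of its symmetrization. Choose real odd polynomials $p_k$ converging there to the sign function. Then $ip_k(\mathcal L)w\to iw$, and $ip_k(\mathcal L)$ is a real polynomial in $\delta$.
\end{proof}

\section{The Upper Bound}\label{upper}

We begin with two ways of adjusting the variational data.

\begin{lemma}\label{adjust}
Let $0<\kappa<1$.
\begin{enumerate}
\item Imposing $\|D_x\|\le1-\kappa$ for all $x$ raises $\cE_L$ by at most $C\sqrt\kappa N$.
\item Suppose $\|D_x\|\le1-\kappa$ and let $\Gamma'$ be any covariance. There is a covariance $\Gamma$ with $\Gamma_{xx}=D_x$ and
\[
|\tr T_R(\Gamma-\Gamma')|\le2m\sqrt\tau\,\kappa^{-1}\textstyle\sum_x\|\Gamma'_{xx}-D_x\| .
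\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Mix each $\Phi_x$ with weight $\kappa$ of the tracial state and replace $\Gamma$ by $(1-\kappa)\Gamma$. The new matrices satisfy $S\le S'\le S+\sqrt{2\kappa}$ and $R'=(1-\kappa)RSS'^{-1}$. Hence $\|(R'-R)S\|\le3\sqrt\kappa$. Since $\|\Gamma\|\le1$, we also have $\sum_{y\ne x}\Gamma_{xy}\Gamma_{xy}^{\mathsf T}\le S_x^2$. Only off-diagonal blocks of $\Gamma$ enter the energy, so the claim follows from the Cauchy--Schwarz inequality and $\|T\|_\HS^2\le m\tau N$.

(2) Put $\epsilon_x=\min(1,\|\Gamma'_{xx}-D_x\|/\kappa)$ and $X=\bigoplus_x\sqrt{1-\epsilon_x}$. Set
\[
\Gamma=X\Gamma'X+\textstyle\bigoplus_x\big(D_x-(1-\epsilon_x)\Gamma'_{xx}\big).
\]
The block added at $x$ has norm at most $\epsilon_x$, so $\Gamma$ is a covariance. Now use $1-X_xX_y\le\epsilon_x+\epsilon_y$ and $\sum_y|\tr T_{xy}(R\Gamma'R^{\mathsf T})_{yx}|\le m\sqrt\tau$.
\end{proof}

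For the rest of this section we fix an even $L$, a number $\kappa>0$, and data $(\Phi,\Gamma)$ with $\|D_x\|\le1-\kappa$. Constants $C$ may depend on $L$ and $\kappa$. Let $\sigma_D$ be the quasi-free state with covariance $D$ on ghost operators $\eta_1,\dots,\eta_L$. The next lemma produces the Gutzwiller operator, with the constraints of \cite{BWG,LLYD}.

\begin{lemma}\label{gutz}
For each of our impurity states $\Phi$ there is an even operator $P$, with $\|P\|\le C$, in the algebra of $\eta$ and of ancillas $\gamma'_1,\dots,\gamma'_m,\gamma''_1,\dots,\gamma''_{m+L}$, with the following property. Define $\cP(A)=\langle P^*A(\gamma')P\rangle$, where $\langle\cdot\rangle$ is the partial expectation in the ancilla vacuum. Put $Q=\cP(1)$ and $Z_a=\cP(\gamma_a)-\frac12\{Q,(R\eta)_a\}$. Then
\begin{equation}\label{constraints}
\sigma_D(\cP(A))=\Phi(A),\quad
\sigma_D(Q\eta_\alpha\eta_\beta)=\sigma_D(\eta_\alpha\eta_\beta),\quad
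\sigma_D(\{\eta_\alpha,Z_a\})=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ denote the pure quasi-free state on $(\eta,f)$ with covariance $\left(\begin{smallmatrix}D&S\\-S&-D\end{smallmatrix}\right)$, and also its vector. Since $\|D\|\le1-\kappa$, the map $A\mapsto A\Omega$ from the algebra of $\eta$ to Fock space is a bijection with bounded inverse. Regard $\Phi$ as a state on $(\gamma',f)$, and purify it by a vector of the same parity as $\Omega\otimes\mathrm{vac}$. This vector equals $P(\Omega\otimes\mathrm{vac})$ for an even $P$ as in the statement. Since $P$ commutes with $f$,
\[
\Omega(\cP(A)B)=\Phi(AB)\quad\text{for all $B$ in the algebra of $f$}.
\]
Taking $B=1$ gives the first identity.

The $L$ vectors $f_\beta\Omega$ are independent, so they span the one-particle space. Hence if $X$ is quadratic in $(\eta,f)$, then $X\Omega=X'\Omega$ for an even polynomial $X'$ in $f$ of degree at most two. As $\Phi$ and $\Omega$ have the same covariance on $f$, we get $\Omega(QX)=\Omega(X)$. Taking adjoints gives $\Omega(XQ)=\Omega(X)$. This proves the second identity, and it shows that $\Omega(Z_af_\beta)=iM_{a\beta}-i(RS)_{a\beta}=0$. By Wick's rule, $\Omega(Z_af_\beta)=\frac i2\sum_\alpha\sigma_D(\{\eta_\alpha,Z_a\})S_{\alpha\beta}$. Since $S$ is invertible, the third identity follows.
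\end{proof}

We now enlarge each site. It carries the ghosts $\eta$, partners $\zeta_1,\dots,\zeta_L$, and further modes $\bar\eta_1,\dots,\bar\eta_m$ with number operator $\bar n$. Four more Majorana operators provide the projection $\pi$ onto an occupied mode, and an even unitary $\varsigma$ with $\varsigma\pi\varsigma^*=1-\pi$. A site is a ghost site when $\pi=1$. We realize the physical operators as
\[
\gamma=R\eta+\bar R\bar\eta,\qquad\bar R=(1-RR^{\mathsf T})^{1/2}.
\]
They satisfy the canonical relations, and $E_0$ is unchanged. For $\lambda\ge1$ and $0<v\le1$, let
\[
\tilde H=H+\sum_x\pi_x\Big(\Phi_x(h_x)-h_x+\frac{iv}2\,\eta_x\cdot\zeta_x+\lambda\bar n_x\Big).
\]
At time $s\ge0$ we want a fraction $e^{-s}$ of ghost sites, with covariances $D_x$. Accordingly, let $u_x$ be the vector with components
\[
\omega(\pi_x)-e^{-s},\qquad\omega(-i\pi_x\eta_{x\alpha}\eta_{x\beta})-e^{-s}D_{x,\alpha\beta}\quad(\alpha<\beta).
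\]
With $\lambda_s=\lambda e^{-bs}$, where $b$ is fixed below, define
\[
F(s)=\min_{\omega\text{ sharp}}\ \lim\frac1N\Big(\omega(\tilde H)+\lambda_s\sum_x|u_x|^2\Big).
\]
The minimum is attained by a diagonal argument, since sharpness is a countable list of conditions, one for each of an exhausting sequence of bounded sets.

Take the quasi-free state with covariance $\Gamma$ on $\eta$, with $\bar n=0$, with $\zeta$ tracial, and with independent labels $\pi_x$ of mean $e^{-s}$. It is sharp and has $u=0$. Hence $F(s)\le C$ and $F(0)\le\lim\cE(\Phi,\Gamma)/N$. Since $\tilde H\ge-CN+\lambda\sum\pi_x\bar n_x$, a minimizer satisfies
\begin{equation}\label{apriori}
\lim\frac1N\sum_x\big(\lambda\,\omega(\pi_x\bar n_x)+\lambda_s|u_x|^2\big)\le C .
\end{equation}
Here and below, $C$ does not depend on $\lambda,v,s$ or $b$.

The main point is that the ghosts of a minimizer obey Wick's rule.

\begin{lemma}\label{wick}
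Let $\omega$ be a minimizer. There are sets $\Lambda^*_n$ with $|\Lambda_n^*|/N\to1$ such that the following holds in each local limit along $x_n\in\Lambda_n^*$. With $p=\omega(\pi)$, there is a covariance $D'$ such that for $Z$ in the algebra of $\eta$,
\[
\omega(\pi Z)=p\,\sigma_{D'}(Z),\qquad
\omega(\pi\psi_aZ)=\frac12\sum_\alpha\omega(\pi\psi_a\eta_\alpha)\,\sigma_{D'}(\{\eta_\alpha,Z\})\quad(Z\text{ odd}).
\]
\end{lemma}

\begin{proof}
Linearizing the penalty at $\omega$ adds bounded on-site terms to $\tilde H$. Call the result $H'$, and in this proof let $\delta=i[H',\cdot\,]$. The operator $H'$ has the form \eqref{ham} and commutes with each $\pi_x$. On $\pi_x=1$, its on-site term at $x$ is quadratic in $\eta,\bar\eta,\zeta$. Moreover $\delta(\pi\zeta)=-v\pi\eta$. Let $\mathcal X$ be the complex span of the fields $\delta^k(\pi\zeta_\alpha)$. We first prove \eqref{gs} for $H'$ and $\mathcal X$.

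Let $\beta_1,\dots,\beta_r$ be compositions of hopping layers and on-site unitary conjugations. Put $A^j_x=c^j_x\,\beta_j(\pi_x\zeta_{x\alpha_j})$, with bounded complex $c^j_x$, and $A=\sum_jA^j$. Adjoin a mode $a_x$ in its vacuum at each site and set $X_j=\sum_x(a_x^*A^j_x+A_x^{j*}a_x)$. The unitary $e^{i\epsilon X_j}$ is the image under $\beta_j$ of a product of on-site unitaries. So conjugating by $e^{i\epsilon X_1}\cdots e^{i\epsilon X_r}$ and discarding the $a_x$ turns $\omega$ into another sharp state.

Expand in $\epsilon$. The first order terms vanish in the vacuum of the $a_x$. By Lemma \ref{count}, the remainder after second order is $O(\epsilon^3)$ for each field, uniformly in $x$ and $n$. In particular each $u_x$ changes by $O(\epsilon^2)$, so the error from linearizing the penalty is $O(\epsilon^4)$. Minimality therefore gives
\[
\lim\frac1N\sum_x\Big(\operatorname{Re}\omega(A_x^*[H',A_x])+\frac12\sum_{j<k}\omega\big([H',A_x^{j*}A_x^k-A_x^{k*}A_x^j]\big)\Big)\ge0 .
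\]
Apply this to the list $(A^1,A^2,-A^1,-A^2)$, choosing the phase of $c^2_x$ site by site. We find that the average over $x$ of $|\omega(\delta(A_x^{1*}A_x^2))|$ tends to zero. The second sum can therefore be dropped in general.

Now let $\beta_t$ be the hopping layer of duration $t$, composed with the evolution under the on-site part of $H'$ for time $t$. By Taylor's formula, $t^{-k}(\beta_t-1)^k(\pi\zeta)$ differs from $\delta^k(\pi\zeta)$ by $t$ times an average of fields from a bounded set. Letting $t\to0$, both conclusions extend to combinations of the $\delta^k(\pi\zeta_\alpha)$ with bounded site-dependent coefficients. Choose these coefficients least favorably at each site. A diagonal argument in $k$ then yields sets $\Lambda_n^*$ along which \eqref{gs} holds in every local limit.

Fix such a limit. By Lemma \ref{alg} and induction, each element of $\mathcal X$ is, up to a negligible field, a sum of terms $\pi Y\phi$. Here $Y$ is even and macroscopic, and $\phi$ is a cavity field or a component of $\eta,\bar\eta,\zeta$. By sharpness, $Y$ acts as a scalar, and so does the anticommutator of two cavity fields. Hence
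\begin{equation}\label{scalar}
\{\phi,B\}\in\mathbb C\pi\qquad\text{for }B\in\mathcal X\text{ and }\phi\in\{\eta_\beta,\psi_a\}.
\end{equation}
We finish with Gaudin's argument \cite{Ga}. By Lemma \ref{hilbert} there are self-adjoint $B_k\in\mathcal X$ with $B_k\Psi\to i\pi\eta_\alpha\Psi$. Put $A_k=\frac12(\pi\eta_\alpha+iB_k)$. Then $A_k\Psi\to0$ and $\pi\eta_\alpha=A_k+A_k^*$. For an odd product $X$ of operators $\eta_\beta,\psi_a$, it follows that
\[
\omega(X\pi\eta_\alpha)=\lim_{k\to\infty}\omega(\{X,A_k^*\}).
\]
Expand the anticommutator and use \eqref{scalar}. If $p>0$, this is Wick's recursion for the state $\omega(\pi\,\cdot)/p$, which gives both formulas. If $p=0$ there is nothing to prove.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{main}]
Let $\omega$ be a minimizer at time $s$. At each site adjoin the ancillas of Lemma \ref{gutz}. Let $\mathcal S$ be an even unitary with $\mathcal S^*\gamma\mathcal S=\gamma'$, and put $V=\varsigma\pi\mathcal SP$. Apply the local channel with Kraus operators $\sqrt\epsilon\,V$ and $(1-\epsilon V^*V)^{1/2}$. The new state is sharp, and we use it as a competitor at time $s+\epsilon$.

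On one site the channel is $1+\epsilon\mathcal D+O(\epsilon^2)$, where
\begin{gather*}
\mathcal D\gamma_a=\pi Z_a-\pi Q(\bar R\bar\eta)_a,\qquad
\mathcal D\big((1-\pi)h\big)=\pi\cP(h),\\
\mathcal D(\pi B)=-\tfrac12\pi\{Q,B\}\quad\text{for $B$ in the algebra of }\eta,\bar\eta,\zeta .
\end{gather*}
We estimate the first order changes in a local limit along $\Lambda^*_n$. The other sites contribute $o(N)$. Note that $p\|D'-D\|\le C|u|$, and that $\sigma_D(Z)$ is a Lipschitz function of $D$.

The hopping energy at our site changes at the rate $\frac i2\sum_a\omega((\mathcal D\gamma_a)\psi_a)$. By Lemma \ref{wick}, the third identity in \eqref{constraints} and the bound $|\omega(\pi\psi_a\eta_\alpha)|\le Cp$, the part containing $Z_a$ is at most $C|u|$. In the other part, split $\bar\eta$ into creation and annihilation operators and move them to the outside. This bounds it by $C\omega(\pi\bar n)^{1/2}$.

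Among the on-site terms, $\omega(\pi\cP(h))-\Phi(h)\omega(\pi Q)$ is at most $C|u|$, by the first identity in \eqref{constraints}. The partner term contributes at most $Cv$, and $\mathcal D(\lambda\pi\bar n)=-\lambda\pi Q\bar n\le0$.

Finally, by the first two identities in \eqref{constraints}, the two kinds of expectations in $u$ change at the rates $-p+O(|u|)$ and $-pD+O(|u|)$. Their targets change at the rates $-e^{-s}$ and $-e^{-s}D$. So $u$ changes at a rate of size at most $C|u|$. Altogether,
\begin{multline*}
F(s+\epsilon)\le F(s)+O(\epsilon^2)\\
+\epsilon\lim\frac1N\sum_x\Big(C|u_x|+(C-b)\lambda_s|u_x|^2+Cv+C\omega(\pi_x\bar n_x)^{1/2}\Big),
\end{multline*}
where the $O(\epsilon^2)$ is uniform in $s$. Choose $b=C+1$, so that the terms containing $u_x$ add up to at most $C^2/(4\lambda_s)$. Using \eqref{apriori}, summing over steps and letting $\epsilon\to0$, we obtain
\[
F(s)\le\lim\frac{\cE(\Phi,\Gamma)}N+Cs\big(\lambda_s^{-1}+v+\lambda^{-1/2}\big).
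\]
On the other hand, $\tilde H\ge E_0-C\sum_x\pi_x$. So \eqref{apriori} gives $\lim E_0/N\le F(s)+Ce^{-s}+C\lambda_s^{-1/2}$. Let $\lambda\to\infty$ and $v\to0$, and then $s\to\infty$. This proves $\lim E_0/N\le\lim\cE(\Phi,\Gamma)/N$. Lemma \ref{adjust}(1) and monotonicity in $L$ remove the restrictions on the data.
\end{proof}

\section{The Lower Bound}\label{lower}

To rule out modes of zero frequency, we give each $\gamma_{xa}$ a partner $\zeta_{xa}$ and put $H^v=H+\frac{iv}2\sum_x\gamma_x\cdot\zeta_x$. Then $\|H^v-H\|\le mvN/2$. In this section $\delta$, $\delta^\circ$ and $\nu$ refer to $H^v$, so that $\delta\zeta=-v\gamma$. Define the cavity fields
\[
\psi^{-1}=-v^{-1}T\zeta,\qquad\psi^{k+1}=\delta^\circ\psi^k\quad(k\ge-1).
\]
Then $\psi^0=\psi$.

A true ground state may be a superposition of several phases. We first select one phase, at a negligible cost in energy.

\begin{lemma}\label{pure}
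Let $O^1,O^2,\dots$ be even self-adjoint fields. There are unit vectors $\Psi_n$ of definite parity whose states $\omega$ have the following properties.
\begin{enumerate}
\item $\omega(H)\le E_0+mvN+o(N)$.
\item Every local limit satisfies \eqref{gs} for $H^v$ and all fields.
\item $\max_x|\Cov_\omega(O^j_x,Y_x)|\to0$ for every $j$ and every even macroscopic $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$ and $\kappa>0$. Among vectors of definite parity, let $\Psi$ minimize
\[
\omega(H^v)-\kappa\sum_{j\le k}\sum_x\omega(O^j_x)^2 .
\]
Then $\Psi$ is a ground state of $H'=H^v-2\kappa\sum_{j,x}\omega(O_x^j)O_x^j$. For self-adjoint $Y$, compare it with the normalized vector $(1+t(Y_x-\omega(Y_x)))\Psi$. At order $t^2$, minimality gives
\[
8\kappa\big(\operatorname{Re}\Cov(O^j_x,Y_x)\big)^2\le\big\|[Y_x,[H',Y_x]]\big\| .
\]
The right side tends to zero by Lemmas \ref{count} and \ref{alg}, and so does the imaginary part of the covariance.

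For each $k$, take $\kappa$ so small that $\|H'-H^v\|\le N/k$ and $\|[H'-H^v,A_x]\|\le1/k$ for all $A$ in the $k$-th of an exhausting sequence of bounded sets. Now let $k$ tend to infinity slowly with $n$.
\end{proof}

We apply the lemma to the fields $\{\psi^j_a,\psi^k_b\}$, $\{\delta^j\gamma_a,\gamma_b\}$ and $\{\delta^j\nu_a,\gamma_b\}$. By (3), the first of these act as scalars in every local limit.

We identify an odd self-adjoint operator $A$ with the vector $A\Psi$, and regard Hilbert space as a real space with inner product $\langle A,B\rangle=\frac12\omega(\{A,B\})$. Then $\omega(AB)=\langle A,B\rangle+i\langle iA,B\rangle$.

The ghosts will be built from the residual forces of Mori's recursion \cite{Mo}. Let $\Pi_x$ be the orthogonal projection onto the span of the $\gamma_{xa}$, and set
\[
\xi^0_{xa}=(1-\Pi_x)\nu_{xa},\qquad\xi^{k+1}_{xa}=(1-\Pi_x)\delta\xi^k_{xa}.
\]
These fields are combinations, with bounded coefficients, of the $\delta^j\gamma_{xb}$ and $\delta^j\nu_{xb}$. Let $\cK^0$ be the space of real combinations of the $\gamma_a$ and $\xi^k_a$ with bounded site-dependent coefficients. The following lemma is our form of the locality of the self-energy.

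\begin{lemma}\label{orth}
Let $A,B\in\cK^0$.
\begin{enumerate}
\item $\max_x|\langle A_x,\phi_x\rangle|\to0$ for every self-adjoint cavity field $\phi$.
\item $\sum_{x\ne y}\langle A_x,B_y\rangle^2=o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On-site odd operators, such as $\gamma$ and $\xi^0$, anticommute with $\phi$. Suppose the claim holds for $\xi^k$ and all $\phi$. By stationarity and \eqref{eom},
\[
\langle\xi^{k+1},\phi\rangle=\langle\delta\xi^k,\phi\rangle
=-\langle\xi^k,\delta^\circ\phi\rangle+\frac12\sum_a\langle\xi^k,\gamma_aY_a\rangle+o(1),
\]
where $Y_a=\{\psi_a,\phi\}$ is macroscopic. The first term on the right is $o(1)$ by induction. By Lemmas \ref{alg}(1) and \ref{pure}(3), $\langle\xi^k,\gamma_aY_a\rangle=\langle\xi^k,\gamma_a\rangle\,\omega(Y_a)+o(1)=o(1)$.

(2) Suppose first that $B$ is on-site. By Lemma \ref{analytic}, $w_{xy}=\langle A_x,B_y\rangle$ satisfies $|w|\le cG^c$. So $\phi_x=\sum_{y\ne x}w_{xy}B_y$ is a cavity field, and $\sum_{y\ne x}w_{xy}^2=\langle A_x,\phi_x\rangle=o(1)$. By symmetry, the claim also holds when $A$ is on-site.

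It remains to treat $A=\xi^j$ and $B=\xi^k$, which we do by induction on $k$. Put $w_{xy}=\langle\xi^j_x,\delta\xi^k_y\rangle+\langle\delta\xi^j_x,\xi^k_y\rangle$. Again $|w|\le cG^c$, so by Lemma \ref{pure}(2),
\[
\sum_{y\ne x}w_{xy}^2=\frac12\,\omega\Big(\delta\Big\{\xi^j_x,\sum_{y\ne x}w_{xy}\xi^k_y\Big\}\Big)=o(1).
\]
Since $\delta\xi^j\in\cK^0$ and $\xi^{k+1}-\delta\xi^k$ is on-site, the claim for $k$ implies the claim for $k+1$.
\end{proof}

Next we construct the impurity states. Compression of a fermionic bath to polylogarithmically many modes also occurs in the work of Bravyi and Gosset \cite{BG} on a single impurity.

\begin{lemma}\label{local}
Fix $q\ge1$ and $\epsilon>0$. For large $n$ and every $x$ there is an impurity state $\Phi_x$ with at most $3mq^2$ bath modes and $\|D_x\|\le1-2^{-q}$, and there are fields $\eta_\alpha,k_a\in\cK^0$, such that:
\begin{enumerate}
\item $|\Phi_x(h_x)-\omega(h_x)|<\epsilon$;
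\item the $\eta_{x\alpha}$, one for each bath mode, are orthonormal, and the matrix $\langle i\eta_{x\alpha},\eta_{x\beta}\rangle$ is within $\epsilon$ of $D_x$;
\item $\|i(\gamma_x-R_x\eta_x)_a-k_{xa}\|<6\cdot2^{-q/2}$, as vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the data in an arbitrary local limit, and return to finite $n$ at the end. Let $\mathcal V$ be the real span of the $\gamma_a$. Let $\cK$ be the closed real span of the $\gamma_a$ and $\xi^k_a$, and $\cB$ that of the $\psi_a^k$, $k\ge0$. By Lemma \ref{orth}, $\cK\perp\cB$. The $\psi^k_a$ have scalar anticommutators and anticommute with $\gamma$. Hence any orthonormal family in $\cB$ is represented by Majorana operators which anticommute with $\gamma$.

By \eqref{eom}, $\delta\psi^k_a\in\psi_a^{k+1}+\mathcal V$ for $k\ge-1$. Together with $\delta\gamma=\psi+\nu$, this shows that the algebraic span of $\gamma,\xi^k,\psi^k$ $(k\ge0)$ is $\delta$-invariant. It also shows that each $\psi^k_a$, $k\ge0$, is a combination of the $\delta^j\gamma_b$ and $\delta^j\nu_b$. Since $\gamma=-\delta\zeta/v$, the vectors $\gamma_a$ and $\psi^k_a$, $k\ge0$, lie in the range of $\delta$. Lemma \ref{hilbert} now gives
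\begin{equation}\label{closed}
i(\mathcal V+\cB)\subset\cK\oplus\cB .
\end{equation}
Let $\sC$ be the compression to $\cB$ of multiplication by $i$. It is an antisymmetric contraction. Put $\sS=(1+\sC^2)^{1/2}$. By \eqref{closed}, for $b\in\cB$ the vector $ib-\sC b$ lies in $\cK$ and has norm $\|\sS b\|$. So there is an isometry $\sU$ from $\cB'=\overline{\operatorname{Ran}\sS}$ into $\cK$ with $ib=\sC b+\sU\sS b$. Multiplying this identity by $i$ gives
\begin{equation}\label{mirror}
i\,\sU b=-\sS b-\sU\sC b\qquad(b\in\cB').
\end{equation}
Let $r_a=-\sU^*\gamma_a$, so that $\|r_a\|\le1$. The component of $i\gamma_a$ in $\cB$ is $\sS r_a$.

Take a finite dimensional subspace $B\subset\cB'$, with projection $\Pi$ and orthonormal basis $f_\alpha$. Let $\Phi$ be the restriction of our state to $(\gamma,f)$, and put $\eta_\alpha=-\sU f_\alpha$. These vectors are orthonormal, and by \eqref{mirror},
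\[
\langle i\eta_\alpha,\eta_\beta\rangle=-\langle\sC f_\alpha,f_\beta\rangle=D_{\alpha\beta}.
\]
Moreover $M_{a\beta}=\langle\sS r_a,f_\beta\rangle$. Hence $(R\eta)_a=-\sU r'_a$, where
\[
r'_a=S_B^{-1}\Pi\sS r_a,\qquad S_B=\big(1+(\Pi\sC\Pi)^2\big)^{1/2}\ \text{ on }B.
\]
By \eqref{closed} and \eqref{mirror},
\begin{equation}\label{err}
i(\gamma-R\eta)_a\in\cK+\sS(r_a-r'_a).
\end{equation}

It remains to choose $B$. Write $\sC=I|\sC|$. For $0\le k<q$, let $r_{ak}$ be the spectral component of $r_a$, with respect to $|\sC|$, in the set
\[
\Delta_k=\{c>0:\ 2^{-k-1}<1-c\le2^{-k}\}.
\]
Let $B$ be spanned by the components of the $r_a$ in $\ker\sC$, and by the vectors $|\sC|^jr_{ak}$ and $I|\sC|^jr_{ak}$ with $0\le j,k<q$. Then $\dim B\le3mq^2$ and $\|D\|\le1-2^{-q}$. The space $B$ is $I$-invariant and splits along the spectral sets. So with $G(c)=\sqrt{1-c^2}$ we have $\sS=G(|\sC|)$ and $S_B=G(\Pi|\sC|\Pi)$.

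Around the midpoint of $\Delta_k$, the function $G$ is analytic and bounded by $\sqrt3\,2^{-k/2}$ on a disc whose radius is three times the half-length of $\Delta_k$. Its Taylor polynomial $p$ of degree $q-1$ therefore satisfies $|G-p|\le3^{1-q}2^{-k/2}$ on $\Delta_k$. By construction $p(\Pi|\sC|\Pi)r_{ak}=p(|\sC|)r_{ak}$. Since $G\ge2^{-(k+1)/2}$ on $\Delta_k$, it follows that
\[
\|S_B^{-1}\Pi\sS r_{ak}-r_{ak}\|\le3^{2-q}\|r_{ak}\| .
\]
On $\ker\sC$ there is no error, and on the rest of the spectrum $\sS\le2^{(1-q)/2}$. Thus
\[
\|\sS(r_a-r_a')\|\le3^{2-q}+2^{(1-q)/2}<6\cdot2^{-q/2}.
\]
By \eqref{err}, this gives (1)--(3) in the local limit, with $\eta_\alpha,k_a\in\cK$.

Call a site $\ell$-good if (1)--(3) can be achieved there using only $\gamma$ and the $\xi^j$ with $j\le\ell$, with coefficients bounded by $\ell$. Approximate our vectors by finite combinations and orthonormalize at level $n$. Since the inequalities are strict, along every sequence $x_n$ there is an $\ell$ such that $x_n$ is $\ell$-good for large $n$. A single $\ell$ then serves for all sites. Otherwise we could choose sites $x_n$ that are not $\ell_n$-good, with $\ell_n\to\infty$.
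\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
Take the data of Lemma \ref{local} and put $\hat\gamma=R\eta$. Inner products and norms of families of vectors are understood as sums over all indices. The hopping energy of $\omega$ is $-\frac14\langle i\gamma,T\gamma\rangle$.

By Lemma \ref{orth}(2), the Gram matrix of all the $\eta_{x\alpha}$ is $1+O$, with $\|O\|_\HS^2=o(N)$. Since $\|T^2\|_\HS^2\le CN$ by \eqref{HD},
\[
\|T\hat\gamma\|^2\le\|T\|_\HS^2+\|T^2\|_\HS\|O\|_\HS\le m\tau N+o(N).
\]
Also $\|T\gamma\|^2\le m\tau N$. The form $\langle iu,Tw\rangle$ is symmetric in $u$ and $w$, so
\[
\langle i\gamma,T\gamma\rangle-\langle i\hat\gamma,T\hat\gamma\rangle=\langle i(\gamma-\hat\gamma),T(\gamma+\hat\gamma)\rangle .
\]
Insert Lemma \ref{local}(3). The term containing $k$ is $o(N)$, by Lemma \ref{orth}(2) and $T_{xx}=0$. By the Cauchy--Schwarz inequality we conclude that
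\begin{equation}\label{kin}
\tfrac14\big|\langle i\gamma,T\gamma\rangle-\langle i\eta,T_R\eta\rangle\big|\le3m\sqrt\tau\,2^{-q/2}N+o(N).
\end{equation}
Let $O_+$ be the positive part of $O$ and put $\eta'=(1+O_+)^{-1/2}\eta$. The Gram matrix of $\eta'$ is at most one, so $\Gamma'_{x\alpha,y\beta}=\langle i\eta'_{x\alpha},\eta'_{y\beta}\rangle$ is a covariance. Furthermore $\|\eta'-\eta\|^2\le\frac14\|O\|^2_\HS=o(N)$, while $\|T_R\eta\|^2$ and $\|T_R\eta'\|^2$ are $O(N)$. Therefore
\[
\tr(T_R\Gamma')=-\langle i\eta,T_R\eta\rangle+o(N),\qquad\sum_x\|\Gamma'_{xx}-D_x\|\le\epsilon N+o(N).
\]
Add tracial bath modes, and zero rows and columns in $\Gamma'$, until each site has $L$ modes. Then apply Lemma \ref{adjust}(2). With \eqref{kin} and Lemma \ref{local}(1), we obtain
\[
\cE_L\le\omega(H)+\big(3m\sqrt\tau\,2^{-q/2}+C2^q\epsilon+o(1)\big)N .
\]
Finally, use Lemma \ref{pure}(1) and let $\epsilon$ and $v$ tend to zero.
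\end{proof}

\section{Existence of the Limits}\label{limits}

\begin{proof}[Proof of Corollary \ref{cubic}]
Choose $d=d_n\to\infty$ realizing the lower limit of $e(d)$, and $d'=d_n'\ge d^2$ realizing the upper limit. Choose $\ell=\ell_n\to\infty$ so that the energies per site of the tori of side $\ell$ are within $1/n$ of $e(d)$ and $e(d')$. Let $\varrho:(\mathbb Z/\ell)^{d'}\to(\mathbb Z/\ell)^d$ be a homomorphism which distributes the unit vectors as evenly as possible among the unit vectors.

Fix $L$ and $\kappa$. Take impurity states with $\|D_x\|\le1-\kappa$ on the smaller torus, and pull them back by $\varrho$. By Theorem \ref{main} and Lemma \ref{adjust}(1), it suffices to show that the minimal values of $N^{-1}\tr(T_R\Gamma)$ on the two tori differ by $o(1)$.

By Lemma \ref{adjust}(2), the constraint on $\Gamma$ may be replaced by the penalty $\lambda\sum_x\|\Gamma_{xx}-D_x\|_1$, with $\lambda=2m/\kappa$. The minimax theorem then gives
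\[
\min_{\Gamma_{xx}=D_x}\tr(T_R\Gamma)=\max_{\|\theta_x\|\le\lambda}\Big(-\tr|T_R+\theta|-\sum_x\tr\theta_xD_x\Big),
\]
where $\theta=\bigoplus\theta_x$ is real antisymmetric. The right side is the maximum of a concave function. On the larger torus it is thus attained at a $\theta$ invariant under $\ker\varrho$, that is, at a pullback. So it is enough to compare $N^{-1}\tr|T_R+\theta|$ on the two tori, uniformly in $\theta$.

Expand the normalized moments of $T_R+\theta$ in closed walks. Up to $O(1/d)$, only those walks contribute in which every direction that occurs is used exactly once forward and once backward. For each pairing and orientation of the steps, the contribution is, up to $O(1/d)$, an average over a uniform starting point and a uniform tuple of distinct directions. The image under $\varrho$ of this law on the larger torus is within $o(1)$, in total variation, of the same law on the smaller one. Hence all moments agree up to $o(1)$. By \eqref{HD}, the spectral measures of $i(T_R+\theta)$ have uniformly bounded exponential moments. Their limits therefore coincide, and so do the limits of their first absolute moments.
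\end{proof}

The complete graph does not satisfy \eqref{HD}, and here we use Crawford's universality estimates \cite[Lemmas 3.4 and 3.5]{Cr}. Let $X_1,\dots,X_k,H_0$ be self-adjoint matrices and $Z(J)=\tr\exp(\beta\sum J_iX_i+H_0)$, with i.i.d.\ $J_i$ of mean $0$ and variance $1$. If $J^{\rm G}$ is standard Gaussian, then for a universal constant $C$,
\begin{equation}\label{univ}
\begin{aligned}
|\mathbb E\log Z(J)-\mathbb E\log Z(J^{\rm G})|&\le9\beta^3\,\mathbb E|J_1|^3\textstyle\sum_i\|X_i\|^3,\\
\mathbb E|\log Z(J)-\mathbb E\log Z(J)|^3&\le C\beta^3\sqrt k\;\mathbb E|J_1|^3\textstyle\sum_i\|X_i\|^3 .
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{random}]
\emph{Reduction to a sparse graph.} We have $\sum\|X_i\|^3=O(\sqrt N)$ and $|E_0+\beta^{-1}\log Z|\le mN/\beta$. So \eqref{univ} shows that $E_0/N$ concentrates around its mean. It also shows that this mean changes by $o(1)$ if we let $g_{xy}=\pm d^{-1/2}$ with probability $d/(2N)$ each, and $g_{xy}=0$ otherwise, where $d=(\log N)^{3/2}$. In the sparse model $E_0/N$ is bounded in $L^2$, because $|E_0|\le CN+C\sum_x(\sum_yg_{xy}^2)^{1/2}$. It is therefore enough to prove convergence in probability for that model.

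With probability tending to one, the following three facts hold. All degrees are $d(1+o(1))$, by Chernoff's bound. The matrix $(g_{xy}^2)$ is within $o(1)$ in norm of the matrix with entries $1/N$, by the matrix Bernstein inequality. There are $N^{o(1)}$ cycles of length at most $k_N=(\log N)^{9/10}$, by a first moment bound. Delete the edges of these cycles, which changes $E_0$ by $N^{o(1)}$, and fix any sequence of such graphs.

Condition \eqref{HD} now holds. Walks shorter than $k_N/3$ lie in a tree, on which $\|W\|\le3$ and the off-diagonal entries of $W^j$ are at most $C_jd^{-1/2}$. Longer walks contribute $o(1)$, since $k_N\gg\sqrt d$. We also have
\begin{equation}\label{mix}
\frac1N\sum_x\Big|\sum_yg_{xy}^2z_y-\frac1N\sum_yz_y\Big|\to0\quad\text{uniformly in }|z_y|\le1 .
\end{equation}
Let $g^{(k)}$ be the matrix of sums of products of $g$ along self-avoiding paths of length $k$. Up to errors of squared Hilbert--Schmidt norm $o(N)$, these matrices obey the Chebyshev recursion $gg^{(k)}=g^{(k+1)}+g^{(k-1)}$. In the same sense, every real polynomial $p$ satisfies
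\begin{equation}\label{cheb}
p(g)=\rho(p)+\textstyle\sum_{k\ge1}c_kg^{(k)},\qquad\rho(p)=\int p\,d\rho,
\end{equation}
with finitely many constants $c_k$.

\emph{Upper bound.} Let $\Phi$ and $\Gamma(t)$ be admissible for $e_L$. Approximate $\Gamma(t)$ in $L^1(\rho)$ by a continuous family of covariances on $\mathbb R$, and evaluate this family at $t=g$. By \eqref{cheb}, the spectral measure of $g$ at all but $o(N)$ sites tends to $\rho$. So the diagonal blocks of the resulting covariance are close to $D$ on average. Lemma \ref{adjust}(2) and Theorem \ref{main} give $\lim E_0/N\le e_L$.

\emph{Lower bound.} Call a field \emph{homogeneous} if all its edge weights are $g$ and its vertex operators do not depend on the site. These fields form an algebra of countable dimension. It is preserved by $\delta$ and $\delta^\circ$, and its odd part by $A\mapsto gA$. Apply Lemma \ref{pure} to a list spanning its even part. On this algebra define the state $\bar\omega(A)=\lim N^{-1}\sum_x\omega(A_x)$, which satisfies \eqref{gs}.

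We claim that each even homogeneous macroscopic monomial $Y$ acts as a scalar in $\bar\omega$. Its variance at each site tends to zero, so we need only show that $\omega(Y_x)$ is asymptotically constant in mean. Because the girth diverges, we may assume that the diagram is a tree with multiple edges. Unless $Y$ is negligible, all edges at the root are double. By $(*)$, up to negligible terms and a constant factor,
\[
Y_x=\prod_j\sum_yg_{xy}^2Z^j_y
\]
with homogeneous $Z^j$. Each factor is macroscopic up to negligible terms. Odd factors tend to zero in norm, and even ones have vanishing variance. The claim now follows from \eqref{mix}.

Define the $\xi^k$ using $\bar\omega$, so that their coefficients are constant, and let $\cK^0$ now be the real span of the $\gamma_a$ and $\xi^k_a$. The induction in Lemma \ref{orth}(1) uses only stationarity and the factorization of the $Y_a$. By the claim, it shows that $\cK^0$ is orthogonal in $\bar\omega$ to all homogeneous cavity fields. The construction in Lemma \ref{local} then applies to $\bar\omega$ without change. It yields one impurity state $\Phi$, and $\eta_\alpha,k_a\in\cK^0$, satisfying (1)--(3) there.

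Next, in the inner product of $\bar\omega$,
\begin{equation}\label{free}
\langle A,p(g)B\rangle=\rho(p)\langle A,B\rangle\qquad(A,B\in\cK^0).
\end{equation}
For on-site $B$ this follows from \eqref{cheb}, since $g^{(k)}B$ is a homogeneous cavity field. Both sides are symmetric in $A$ and $B$, and $\delta$ is antisymmetric for both. So the induction in Lemma \ref{orth}(2) gives the general case.

Consider the positive matrix-valued measures
\[
\frac1N\sum_{x,y}\mathbf 1_{dt}(g)_{xy}\,\omega(\eta_{x\alpha}\eta_{y\beta}).
\]
By \eqref{free}, the moments of their real parts converge to those of $\rho$ times the identity. Their limit therefore has the form $(1+i\Gamma(t))\rho(dt)$, where the $\Gamma(t)$ are covariances. By (2), $\int\Gamma\,d\rho$ is within $\epsilon$ of $D$.

We repeat the estimate \eqref{kin}. By \eqref{free} with $p(t)=t$, the term containing $k$ vanishes. By \eqref{free} with $p(t)=t^2$, each component of $g\gamma$ and $gR\eta$ has norm at most one. So the hopping energy per site is within $3m2^{-q/2}$ of $\frac14\int t\tr(R^{\mathsf T}\sj R\,\Gamma(t))\rho(dt)$. Mixing $\Gamma(t)$ with weight $2^q\epsilon$ of a constant covariance restores $\int\Gamma\,d\rho=D$. Letting $\epsilon,v\to0$, we obtain $e_L\le\lim E_0/N+3m2^{-q/2}$ for $L\ge3mq^2$. Together with the upper bound, this proves the theorem.
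\end{proof}

\end{document}
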